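\documentclass[a4paper,10pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Local stability implies global stability\\ for the delayed Ricker equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The delayed Ricker equation $N_{n+1}=N_n\exp(r(1-N_{n-d}))$ describes a population whose growth responds to its density $d$ generations earlier. Levin and May determined in 1976 when its positive steady state is locally stable, and conjectured that it then attracts every positive solution. This was known for $d=0$ and, by a computer-assisted proof, for $d=1$. We prove the conjecture for every $d\ge2$, including the critical growth rate. The proof compares the distribution of frequencies in an arbitrary bounded solution with the single frequency at which the linearized equation loses stability. Consequently, for all $d\geq 0$, the steady state is globally asymptotically stable if and only if $r\le 2\sin\frac{\pi}{4d+2}$.
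\end{abstract}

\section{Introduction}
The difference equation
\begin{equation}\label{eq:N}
N_{n+1}=N_n\exp\bigl(r(1-N_{n-d})\bigr)
\end{equation}
is a basic model of delayed negative feedback in populations with discrete generations \cite{ricker,levinmay}. The growth rate $r$ and the initial values $N_{-d},\dots,N_0$ are positive, and the delay $d\ge0$ is an integer. With $x_n=\log N_n$ and $y_n=N_n-1$, it reads
\begin{equation}\label{eq:x}
x_{n+1}=x_n-ry_{n-d},\qquad y_n=e^{x_n}-1.
\end{equation}
We call the steady state $N=1$ \emph{globally stable} if it is Lyapunov stable and attracts all positive solutions. Its local stability is governed by the following theorem of Levin and May \cite{levinmay}.

\begin{theorem}\label{th:lm}
Let $r_d=2\sin\frac{\pi}{4d+2}$. All roots of $z^{d+1}-z^d+r=0$ lie in the open unit disc if $0<r<r_d$. At least one root lies outside the closed disc if $r>r_d$.
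\end{theorem}

The Levin--May conjecture states that local stability implies global stability. It is the discrete counterpart of Wright's conjecture for the delayed logistic equation \cite{wright}, which was proved with computer assistance in \cite{banhelyi,vdbj}; see \cite{diaz} for recent work on related nonlinearities. Such statements cannot be taken for granted: the corresponding one for Clark's equation with negative Schwarzian derivative is false \cite{jimenez}.

Liz, Tkachenko and Trofimchuk \cite{liz} obtained global stability of (\ref{eq:N}) for $r(d+1)<3/2$. The best results known to us are the following.

\begin{theorem}\label{th:known}
The steady state of equation (\ref{eq:N}) is globally stable in each of these cases:
\begin{enumerate}
\item[(i)] $d=0$ and $r\le r_0=2$ (see \cite{cull});
\item[(ii)] $d=1$ and $r\le r_1=1$ (Bartha, Garab and Krisztin \cite{bgk}, computer-assisted);
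\item[(iii)] $r(d+1)<\frac32+\frac1{2(d+1)}$ (Tkachenko and Trofimchuk \cite{tt}).
\end{enumerate}
\end{theorem}

For every $d\ge2$, this leaves an interval of growth rates below $r_d$ undecided. Here we close all these gaps, which proves the conjecture. The argument requires numerical constants, but no computer.

The argument has a loose parallel in Bernard's proof that, for a scalar linear equation, the discrete delay is the least stable among delay distributions with a given mean \cite{bernard,crauste}. An oscillation imposes conditions on a cosine average and a sine average of a distribution, and these conditions are shown to be incompatible by comparison with an extremal, atomic distribution. We make a similar comparison for the distribution of \emph{frequencies} of a solution of the nonlinear equation. The extremal distribution is then the Dirac mass at the critical frequency. We also use Wright's method of amplitude estimates \cite{wright}, and the combination of quadratic inequalities in the frequency domain that is familiar from absolute stability theory \cite{popov,iqc}. What makes the comparison sharp is a further identity, obtained by grouping a product of three delayed values in two ways.

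Section \ref{s:pre} bounds the amplitude of solutions and gives a criterion for global stability. Section \ref{s:q} derives a quadratic inequality satisfied by bounded solutions, and section \ref{s:f} carries out the comparison of frequencies. The main theorem is in section \ref{s:g}.

\section{Preliminary results}\label{s:pre}
Put $\tau=d+\frac12$. In view of Theorem \ref{th:known}, we assume until section \ref{s:g} that
\begin{equation}\label{eq:range}
d\ge2,\qquad \frac{3d+4}{2(d+1)^2}\le r\le r_d .
\end{equation}
Thus $r\ge5/9$ if $d=2$, and $r\tau\ge91/64$ if $d\ge3$. Write $r=2\sin\vartheta$ with $0<\vartheta\le\pi/(4\tau)$, and define
\[
\eps=\frac{r^2}4,\quad \kappa=1-2\eps,\quad L=\frac\pi2\,\frac{\sin\vartheta}{\vartheta},\quad
q=\frac{1-4\eps/3}{L+2\eps/3},\quad \lambda=1-q,\quad \eps'=\tfrac23\lambda\eps .
\]
Then $qL=\kappa+\eps'$ and $r\tau\le L\le\frac\pi2(1-r^2/24)$. These quantities lie in the following ranges:
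\[
\begin{array}{c|ccc}
 & \eps & L & q\\ \hline
d=2 & [25/324,\ \sin^2(\pi/10)] & [1.545,\,1.551] & [0.542,\ 0.561]\\
d\ge3 & (0,\ \sin^2(\pi/14)] & [1.557,\,1.571] & [0.587,\ 0.637-\eps]
\end{array}
\]
Here $\sin^2(\pi/10)=0.09549\ldots$ and $\sin^2(\pi/14)=0.04951\ldots$. A \emph{complete solution} is a solution $(x_n)$ of (\ref{eq:x}) that is defined and bounded on all of $\mathbb Z$.

\begin{lem}\label{l:complete}
If zero is the only complete solution, then the steady state is globally stable.
\end{lem}

\begin{proof}
Increments of $x$ are less than $r$. If $n\ge d$ and $x_{n+1}>x_n$, then $x_{n-d}<0$, so $x_{n+1}<r(d+1)$. Hence $y$ has an upper bound $Y>0$. In the same way, $x_{n+1}<x_n$ implies $x_{n+1}>-r(d+1)Y$. Solutions are therefore bounded, uniformly over bounded sets of initial values of $x$.

If attractivity or stability failed, there would be uniformly bounded solutions $x^{(j)}$ and times $n_j\to\infty$ such that $|x^{(j)}_{n_j}|$ stays away from zero. A pointwise limit point of the sequences $n\mapsto x^{(j)}_{n_j+n}$ would be a nonzero complete solution.
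\end{proof}

\begin{lem}\label{l:amp}
Every complete solution satisfies $-0.62\le y_n\le0.78$ for all $n$.
\end{lem}

\begin{proof}
Summing (\ref{eq:x}) gives
\begin{equation}\label{eq:sum}
x_{n+d+1}=x_n-r\sum_{j=0}^d y_{n-j}.
\end{equation}
Suppose that $y\ge-Z$, with $Z>0$. Then $x_{n-j}\ge x_n-jrZ$. Inserting this in (\ref{eq:sum}) and maximizing over $x_n$, we obtain
\[
\sup x\le U(Z):=r(d+1)-1-\log\Bigl(r\sum_{j=0}^de^{-jrZ}\Bigr).
\]
The function $U$ increases with $r$, and $0\le U'(Z)\le rd/2\le\pi/4$. We claim that $U(0.62)\le0.575$. For $r=r_d$ and $d=2,3,4,5$, its values are below $0.572$, $0.571$, $0.570$, $0.569$. For $d\ge6$, convexity of the exponential gives $r\sum_j e^{-jrZ}\ge r/2+(1-e^{-r\tau Z})/Z$. The resulting bound only increases when we replace first $r\tau$ by $\pi/2$ and then $r/2$ by $r_6/2$, and its value is then below $0.5742$. This proves the claim.

Next, suppose that $x\le M$, with $M>0$, and let $Y=e^M-1$. After passing to a limit of shifts, we may assume that $\inf x=x_{n+d+1}$ for some $n$. Then $x_n\ge0$. Put $s=M-x_n$. Since $x_{n-j}\le\min(M,x_n+jrY)$, convexity gives
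\[
y_{n-j}\le Y-\frac YM(s-jrY)_+,\qquad \sum_{j=0}^d(s-jrY)_+\ge\frac s2+\frac{s^2}{2rY}.
\]
In the second inequality we used $s\le(d+1)rY$. Insert these bounds in (\ref{eq:sum}) and maximize over $s$. Using $r\tau\le\frac\pi2(1-r^2/24)$ and $r\le r_2$, we find
\[
-\inf x\le r\tau Y-\frac M2+\frac{r^2Y^2}{8M}\le\Phi(M):=1.546\,Y-\frac M2+0.048\,\frac{Y^2}M .
\]
The function $\Phi$ is convex, with $\Phi(0.575)<0.9644$ and $\Phi(0.874)<1.83$. Hence
\[
1-e^{-\Phi(M)}\le0.619+1.11\,(M-0.575)\qquad(0.575\le M\le0.874).
\]
If $Z:=-\inf y$ were at least $0.62$, we could take $M=0.575+\frac\pi4(Z-0.62)\le0.874$. This would give $Z\le0.619+0.88\,(Z-0.62)<Z$. Therefore $y\ge-0.62$, and $y\le e^{0.575}-1<0.78$.
\end{proof}

A \emph{local function} $F_n$ is a fixed continuous function of finitely many of the values $y_{n+j}\in[-0.62,0.78]$. We usually omit the index $n$. We write $F\preceq F'$ if there is a local function $V$ such that $F_n\le F'_n+V_{n+1}-V_n$ along every complete solution, and $F\simeq F'$ if equality holds. In particular, $F$ is equivalent to each of its shifts.

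The \emph{symbol} $\hat F(\omega)$ of a linear local function is obtained by substituting $y_n=e^{in\omega}$ and dividing by $e^{i(n+1/2)\omega}$. A \emph{quadratic form} is a finite sum of products $FF'$ of real linear local functions. Its symbol is the corresponding sum of the terms $\operatorname{Re}(\hat F\hat F'^*)$, where $*$ denotes complex conjugation.

\begin{prop}\label{p:crit}
Let $Q$ be a quadratic form whose symbol $W$ is nonnegative on $[0,\pi]$. If $Q+\delta_0\,y_{n-d}^4\preceq0$ for some $\delta_0>0$, then the steady state is globally stable.
\end{prop}

\begin{proof}
Take a complete solution, and let $y^T$ agree with $y$ for $|n|\le T$ and vanish elsewhere. Its distribution of frequencies is the positive measure $d\rho_T=\pi^{-1}|\sum_n y^T_ne^{-in\omega}|^2d\omega$ on $[0,\pi]$. By Parseval's identity, $\sum_nQ_n(y^T)=\int W\,d\rho_T\ge0$. Summing the hypothesis over $|n|\le T$ therefore gives
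\[
\delta_0\sum_{|n|\le T}y_{n-d}^4\le \mathcal B_T .
\]
Here $\mathcal B_T$ is a fixed continuous function of finitely many values of $y$ near the indices $\pm T$, and it vanishes when these values do. Since $\mathcal B_T$ is bounded, $\sum y_n^4$ converges, so $y_n\to0$ as $n\to\pm\infty$. Then $\mathcal B_T\to0$, so $y=0$. Now apply Lemma \ref{l:complete}.
\end{proof}

\section{A quadratic inequality for complete solutions}\label{s:q}
For a local function $F$, let $\bar F_n=(F_{n+d}+F_{n+d+1})/2$. We use the linear local functions
\begin{gather*}
a=y_{n+d+1},\qquad c=y_{n-d},\qquad m=\frac{y_n+y_{n+1}}2,\qquad v=\frac{y_n-y_{n+1}}r,\\
p=v-c,\qquad b=\bar m+\eps v,\qquad \sigma=b+\kappa c,\qquad P=\bar p+\kappa p .
\end{gather*}
Put $\zeta=rc/2$ and $\chi=\zeta\coth\zeta-1$. Equation (\ref{eq:N}) says that $v=\frac2r(1+m)\tanh\zeta$. With $g=v\chi$, this becomes
\begin{equation}\label{eq:mc}
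mc=p+g .
\end{equation}
We have $\bar c=m$, $\bar v=m+\bar p$ and $\overline{mc}=\bar m\,m+\eps\bar v v$. Applying the bar to (\ref{eq:mc}) thus gives
\begin{equation}\label{eq:mb}
mb=\bar p+\bar g-\eps v\bar p .
\end{equation}
Let $w=vc\ge0$. Computing the product $bmc$ from (\ref{eq:mc}) and from (\ref{eq:mb}), we obtain the central identity
\begin{equation}\label{eq:key}
c\bar p-bp=\eps w\bar p+bg-c\bar g .
\end{equation}
Its left side is a quadratic form. Its right side contains the dissipative term $-\kappa cg$, because $b=\sigma-\kappa c$ and $cg\ge0$.

We fix the following constants. Those to the right of the double line are used in section \ref{s:f}.
\[
\begin{array}{c|cccc||cccccc}
 &\theta&\eta&\gamma&\beta_0&\mu&\nu&\alpha&\beta_1&\beta_2&B\\ \hline
d=2&0.15&0.05&2.12&0.325&0.3825&0.135&0.287&1.27&1.6&1.22\\
d\ge3&1/12&0.02&1.91&0.204&0.44&0.08&0.245&1.06&1.42&1.19
\end{array}
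\]
Let $R=\theta+0.62$, and define
\[
P'=P-\theta\sigma,\qquad \ell_1=\bar p+p/3,\qquad \ell_2=a+c+P'/\kappa,
\]
\begin{align*}
Q_0&=c\bar p-bp-\lambda mc-\eps' ap,\\
Q&=Q_0+\frac{P'^2-R^2\sigma^2}{2\kappa}-\beta_0\eps\bar p^2-\gamma\eps\ell_1^2-\eta\kappa\ell_2^2 .
\end{align*}

\begin{prop}\label{p:Q}
There is $\delta_0>0$ such that $Q+\delta_0c^4\preceq0$.
\end{prop}

\begin{proof}
\emph{Step 1: elementary bounds.} Note that $\zeta^2=\eps c^2$. The continued fraction of $\zeta\coth\zeta$ shows that $\varrho=\zeta^2/(3\chi)$ lies in $[1,1+\zeta^2/15]$. It follows that $\zeta\tanh\zeta=\zeta^2/(1+\chi)\le3\chi$. Since $\eps w=(1+m)\zeta\tanh\zeta$ and $cg=w\chi$, Lemma \ref{l:amp} gives
\begin{equation}\label{eq:wg}
\eps w^2\le5.34\,cg,\qquad |g|\le0.26\,\eps w,\qquad w\ge0.37c^2 .
\end{equation}
Moreover, $mg-\frac\eps3wp=\frac gc\bigl(g-(\varrho-1)p\bigr)$ for $c\ne0$, with $|g|\le0.463\,\eps c^2$ and $|p|\le0.64$. Hence
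\begin{equation}\label{eq:mg}
mg\le\tfrac\eps3wp+0.51\,\eps\,cg .
\end{equation}

\emph{Step 2: the cosine constraint.} Let $e(y)=y-\log(1+y)$. By (\ref{eq:x}), $e(y_{n+1})-e(y_n)=-rp_n$. Thus $p\simeq0$, and $mc\simeq g$. Summation by parts gives $ve(c)\simeq-y_{n+1}p_{n-d}\simeq-ap$. Therefore
\[
mc+\tfrac23\eps\,ap\simeq g-\tfrac23\eps\,ve(c)=g\Bigl(1-\varrho\,\frac{2e(c)}{c^2}\Bigr).
\]
The function $2e(c)/c^2=\int_0^12s\,(1+cs)^{-1}ds$ is convex. It is at least $1-\frac23c$ for $c<0$, and at most $1-0.424c$ for $0<c\le0.78$. In the latter range, $\varrho\le1+0.005c$. Since $g$ has the sign of $c$,
\begin{equation}\label{eq:popov}
0.41\,cg\preceq mc+\tfrac23\eps\,ap .
\end{equation}
Next, $a\bar g\simeq mg$, so $-c\bar g\simeq mg-(a+c)\bar g$. Combining this with (\ref{eq:key}), (\ref{eq:mg}) and (\ref{eq:popov}) yields
\begin{equation}\label{eq:Q0}
Q_0\preceq\eps w\ell_1+\sigma g-(a+c)\bar g-(\kappa+0.41\lambda-0.51\eps)\,cg .
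\end{equation}

\emph{Step 3: the amplitude constraint.} By (\ref{eq:mc}) and (\ref{eq:mb}),
\[
\Theta:=P'+\bar g=(m-\theta)\sigma+\eps v\bar p-\kappa g .
\]
Let $s=|y_{n+1}-y_n|/2=\sqrt\eps\,|v|$ and $\psi=\chi/\sqrt\eps$. Then $|g|=s\psi$ and $s\psi^2\le0.26\sqrt\eps\,cg$. Both $y_n$ and $y_{n+1}$ lie within $R$ of $\theta$, so $|m-\theta|\le R-s$. Hence $|\Theta|\le(R-s)|\sigma|+s(\sqrt\eps\,|\bar p|+\kappa\psi)$, and the Cauchy--Schwarz inequality gives
\[
\Theta^2\le R(R-s)\sigma^2+2Rs(\eps\bar p^2+\kappa^2\psi^2),\qquad
\sigma g\le\frac{Rs}{2\kappa}\sigma^2+\frac{\kappa}{2R}s\psi^2 .
\]
By (\ref{eq:N}), $s\le0.89(1-e^{-0.78r})$, which implies $Rs/\kappa\le\beta_0$. Also $R+1/(2R)\le1.42$. Since $P'^2\le\Theta^2-2P'\bar g$, we get
\begin{equation}\label{eq:sector}
\frac{P'^2-R^2\sigma^2}{2\kappa}-\beta_0\eps\bar p^2\le-\sigma g-\frac{P'\bar g}\kappa+0.37\kappa\sqrt\eps\,cg .
\end{equation}

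\emph{Step 4: absorbing the errors.} Let $f=\kappa+0.41\lambda-0.51\eps-0.37\kappa\sqrt\eps$. Adding (\ref{eq:Q0}) and (\ref{eq:sector}), we find
\[
Q\preceq(\eps w\ell_1-\gamma\eps\ell_1^2)-(\bar g\ell_2+\eta\kappa\ell_2^2)-f\,cg
\le\frac{\eps w^2}{4\gamma}+\frac{\bar g^2}{4\eta\kappa}-f\,cg .
\]
Since $\bar g^2\le\overline{g^2}\simeq g^2$, (\ref{eq:wg}) gives $Q\preceq(f_0-f)cg$, where
\[
f_0=1.335\Bigl(\frac1\gamma+\frac{0.0676\,\eps}{\eta\kappa}\Bigr).
\]
For $d=2$, we have $f_0<0.843$ and $f>0.847$. For $d\ge3$, we have $f_0<0.948$ and $f>0.95$. Finally, $cg$ dominates a positive multiple of $c^4$, by (\ref{eq:wg}).
\end{proof}

\section{Comparison with the critical frequency}\label{s:f}
It remains to show that the symbol $W$ of $Q$ is nonnegative. When $r=r_d$, the symbol vanishes at the critical frequency $\pi/(2d+1)$. The claim is then that the Dirac mass at this frequency minimizes $\int W\,d\rho$ among all probability distributions $\rho$.

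For $\omega\in[0,\pi]$, define
\begin{gather*}
u=\omega/2,\quad k=\cos u,\quad h=\sin^2u,\quad \Omega=\frac{\sin u}{\sin\vartheta},\quad D=\Omega^2-1,\quad \xi=\frac u\vartheta,\quad \phi=\tau\omega,\\
C=k\cos\phi,\qquad S=\Omega\sin\phi,\qquad \Pi=1+\Omega^2-2S .
\end{gather*}
Then $h=\eps\Omega^2$ and $\phi\le\pi\xi/2$. Also
\begin{equation}\label{eq:Pi}
\Pi\ge\Omega^2\cos^2\phi,\qquad \Pi\ge(\Omega-1)^2 .
\end{equation}
The first lemma gives a supporting line for the curve $(D,C)$. When $r=r_d$, it is the tangent at the critical frequency.

\begin{lem}\label{l:line}
For all $\omega\in[0,\pi]$, we have $C\ge-LD/2$.
\end{lem}

\begin{proof}
If $\xi\ge1$, then $\cos\phi\ge-\frac\pi2(\xi-1)$, while $k(u-\vartheta)\le\sin u-\sin\vartheta$ by concavity. Thus $C\ge-L(\Omega-1)\ge-LD/2$.

If $\xi\le1$, the product formula for the cosine gives $\cos\phi\ge\cos(\pi\xi/2)\ge\frac\pi4(1-\xi^2)$. Since $\tan u\le\xi\tan\vartheta$,
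\[
-D\sin^2\vartheta=\sin(\vartheta-u)\sin(\vartheta+u)\le(1-\xi)\vartheta\,(1+\xi)k\sin\vartheta .
\]
Hence $-LD/2\le\frac\pi4k(1-\xi^2)\le C$.
\end{proof}

Let $\beta=\beta_1-\beta_2h$, and define
\begin{gather*}
A'=2\mu-\frac{2\nu\eps}\kappa,\qquad A=q+A'D,\qquad J'=1+\nu+\frac{4\alpha\eps}\kappa,\qquad J=qL-J'\eps D,\\
G=\frac{2\mu}\kappa(k^2+\kappa^2)-2\eps\Bigl(1+\nu+\beta+\frac{\alpha h}\kappa\Bigr)-J .
\end{gather*}

\begin{lem}\label{l:red}
We have $W\ge W_*:=\frac12JD+AC+BC^2+\frac12G\,\Pi$.
\end{lem}

\begin{proof}
Let $z=e^{i\phi}$ and $t=S-1$, so that $\Pi=D-2t$. The symbols of $a,c,m,v$ are $z,z^{-1},k,-i\Omega$, and the bar multiplies symbols by $kz$. Thus
\[
\hat p=-i\Omega-z^{-1},\qquad \hat P=(kz+\kappa)\hat p,\qquad \hat\sigma=k^2z-i\eps\Omega+\kappa z^{-1},\qquad|\hat p|^2=\Pi.
\]
Let $W_0$ be the symbol of $Q_0$. Expanding, and using $k^2=\kappa+\eps(1-D)$, we find
\begin{align*}
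W_0&=qC+2Ct+(qL-\eps D)t-\eps\Pi+2C^2+2\eps'\cos^2\phi,\\
|\hat P|^2&=(k^2+\kappa^2)\Pi+2\kappa C(D-2t),\\
-\operatorname{Re}(\hat P\hat\sigma^*)&=2\kappa C(C-t)-2\eps DC-\kappa\eps(\Pi+Dt),\\
|\hat\sigma|^2&=4\kappa C^2+\eps h\Pi+4\eps^2Dt,\\
|\hat\ell_1|^2&=\frac{|\hat P|^2}{3\kappa}+\Bigl(k^2-\frac\kappa3\Bigr)\Bigl(1-\frac1{3\kappa}\Bigr)\Pi,\\
\kappa|\hat\ell_2|^2&=4Ct-4\theta(k^2+\kappa)\cos^2\phi+|\hat P'|^2/\kappa .
\end{align*}
With $\eta_1=\frac12-\eta$, the tabulated constants satisfy
\[
\gamma\eps\le3\theta\eta_1,\qquad\mu=(1-\theta)\eta_1,\qquad\nu=2\theta\eta_1,\qquad\alpha\ge R^2/2-\eta_1\theta^2 .
\]
They also satisfy $\beta\ge\beta_0k^2+\gamma(k^2-\frac\kappa3)(1-\frac1{3\kappa})$. It suffices to check this at $k=0$ and at $k=1$, where $(1-\frac\kappa3)(1-\frac1{3\kappa})\le\frac49$. Therefore
\[
W\ge W_0-4\eta Ct+4\theta\eta(1+\kappa)C^2+\frac{\mu|\hat P|^2-\nu\operatorname{Re}(\hat P\hat\sigma^*)-\alpha|\hat\sigma|^2}{\kappa}-\eps\beta\Pi .
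\]
The terms in $Ct$ cancel, because $2-4\eta-4\mu-2\nu=0$. After using $\cos^2\phi\ge C^2$, the coefficient of $C^2$ is $2+2\nu-4\alpha+2\eps'+4\theta\eta(1+\kappa)\ge B$. The other terms add up to $AC+Jt+\frac12(G+J)\Pi$. Substituting $t=(D-\Pi)/2$ proves the lemma.
\end{proof}

We need numerical bounds on the coefficients. Using $\eps D=h-\eps$, we can write $J=qL+J'\eps-J'h$ and
\[
G=4\mu-1-\eps'-(1+3\nu+2\beta_1)\eps+\frac{(8\mu-4\alpha)\eps^2}\kappa
+\Bigl(1+\nu-2\mu+2\beta_2\eps-\frac{(4\mu-2\alpha)\eps}\kappa\Bigr)h .
\]
For fixed $h$, both are decreasing in $\eps$. Evaluation at the ends of the ranges of $\eps$ gives
\begin{equation}\label{eq:tab}
\begin{array}{c|c}
d=2&d\ge3\\ \hline
0.733\le A'\le0.741,\quad J'\eps\le0.1214&0.871\le A'\le0.88,\quad J'\eps\le0.0562\\
J\ge0.959-1.271h&J\ge0.97-1.134h\\
0.145+0.562h\le G\le0.217+0.53h&0.586+0.27h\le G\le0.76+0.2h
\end{array}
\end{equation}
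In particular, $G>0$.

\begin{lem}[Low frequencies]\label{l:low}
We have $W_*\ge0$ if $D\le2/5$, if $d=2$ and $D\le2$, or if $d\ge3$ and $\phi\le\pi$.
\end{lem}

\begin{proof}
Suppose that $D\le2/5$. The convex function $F(X)=\frac12JD+AX+BX^2$ satisfies
\[
F(-LD/2)=\tfrac14D^2(BL^2-2A'L-2J'\eps),\qquad F'(-LD/2)=q-(BL-A')D .
\]
The first quantity is nonnegative, since $BL^2-2A'L$ exceeds $0.62$ for $d=2$ and $0.14$ for $d\ge3$. The second is positive, since $0<BL-A'\le1.16$. By Lemma \ref{l:line}, $W_*\ge F(C)\ge0$.

Now let $D\ge2/5$. By (\ref{eq:Pi}), $W_*\ge\frac12JD+AC+(B+G\Omega^2/(2k^2))C^2$. It suffices to prove that
\begin{equation}\label{eq:disc}
A^2\le D\bigl(2BJ+(J/k^2)\,G\,(1+D)\bigr).
\end{equation}

If $d\ge3$ and $\phi\le\pi$, then $h\le\sin^2(\pi/7)$, so $J\ge0.756$ and $J/k^2\ge0.93$. Also $\Omega\le\pi/(r\tau)$, so $D\le3.89$. Thus (\ref{eq:disc}) follows from
\[
(0.637+0.88D)^2\le D(2.34+0.54D).
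\]
This holds at $D=0.4$ and $D=3.89$, and between them by convexity.

If $d=2$ and $D\le2$, then $h\le0.2865$, so $J/k^2\ge0.83$. For fixed $D$ in this range, $J$ and $G$ decrease with $\eps$. Hence $J\ge0.838-0.1214D$ and $G\ge0.199+0.053D$. The right side of (\ref{eq:disc}) is therefore at least $D(2.209-0.088D+0.043D^2)\ge2.16D$. The left side is at most $(0.561+0.741D)^2$. This is below $2.16D$ at $D=0.4$ and $D=2$, and hence between them.
\end{proof}

At high frequencies we use two other forms of $W_*$. With $\delta=\Omega-1$, (\ref{eq:Pi}) gives
\begin{equation}\label{eq:easy}
W_*\ge\tfrac12(G+J)\delta^2+J\delta+AC .
\end{equation}
This is effective unless $C$ is close to $-k$. For that case, we expand around $(C,S)=(-k,0)$:
\begin{equation}\label{eq:E}
W_*=E+\frac\mu\kappa(\kappa-k)^2(1+\Omega^2)+(k+C)\bigl(A-B(k-C)\bigr)-GS,
\end{equation}
where
\[
E=(4\mu-q)k+Bk^2-1-\eps'-2\nu\eps+\frac{4\alpha\eps+2\nu k}\kappa(h-\eps)-\Bigl(\beta+\frac{\alpha h}\kappa\Bigr)(h+\eps).
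\]

\begin{lem}[High frequencies, $d=2$]\label{l:two}
If $d=2$ and $D\ge2$, then $W_*\ge0$.
\end{lem}

\begin{proof}
Here $h\ge3\eps>0.2314$ and $\phi=5u$. Put $h_j=\sin^2(j\pi/10)$. If $h\ge h_3$, then $C\ge0$ and $\delta\ge1.6$. By (\ref{eq:tab}) and (\ref{eq:easy}), $W_*\ge\delta(0.1975\delta-0.312)>0$.

Otherwise, $s=h_2-h$ lies in $[-0.3091,0.1141]$. The formula for $\sin5u$ gives
\[
S=\frac{16}{\sqrt\eps}\,h(h_4-h)\,s,\qquad 3.236\le\frac1{\sqrt\eps}\le3.6 .
\]
Bounding each coefficient of $E$ over the range of $\eps$, we get
\[
E\ge0.969k+1.22k^2-1.055+(0.104+0.319k)(h-0.0955)-(1.27-1.245h)(h+0.0955).
\]
Also $A\ge2.008$.

Suppose that $s\le0$. Then $A\ge2Bk$, and $k\ge0.809+0.716s$ by concavity. It follows that $E\ge0.247+1.9s$. Moreover, $G\ge0.339$ and $h(h_4-h)\ge0.163$, so $-GS\ge2.8|s|$. By (\ref{eq:E}), $W_*>0$.

Suppose that $s\ge0$. Then $k\ge0.809+0.593s$, and so $E\ge0.247+1.72s$. Since $k\le0.877$ and $\cos\phi\le-0.805$, the third term of (\ref{eq:E}) is at least $-0.023$. Finally,
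\[
GS\le(0.401-0.53s)(11.13-12.29s)\,s\le4.47s-10s^2 .
\]
Hence $W_*\ge0.224-2.75s+10s^2>0$.
\end{proof}

\begin{lem}[High frequencies, $d\ge3$]\label{l:three}
If $d\ge3$ and $\phi\ge\pi$, then $W_*\ge0$.
\end{lem}

\begin{proof}
The ratio $\Omega=\sin(\xi\vartheta)/\sin\vartheta$ increases with $\xi$ and decreases with $\vartheta$, as long as $\xi\ge1$ and $\xi\vartheta\le\pi/2$. Since $\vartheta\le\pi/14$,
\begin{equation}\label{eq:Om}
\xi\ge2\Rightarrow\Omega^2\ge3.8,\qquad\xi\ge4\Rightarrow\Omega\ge3.5,\qquad\xi\ge\tfrac{16}3\Rightarrow\Omega^2\ge17.4 .
\end{equation}
In particular, $A\ge3>2B$. Use $q\le0.637-\eps$, $\eps'\le0.276\eps$ and $\alpha/\kappa\le0.245+0.544\eps$ in the definition of $E$. This gives
\begin{gather*}
E\ge E_0(k)+\eps(0.84k+1.58h-1.55)\ge E_0(k)-0.71\eps k^2\ge E_0(k)-0.18/\Omega^2,\\
E_0(k):=-0.885+1.283k-0.1k^2-0.16k^3+1.175k^4 .
\end{gather*}
On $[0,1]$, the polynomial $E_0$ is increasing and is at least $1.2k-0.885$. We also note that $\frac\mu\kappa(\kappa-k)^2\ge0.488(0.9-k)^2$ for $k\le0.9$.

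\emph{Case 1: $S\le0$.} The last three terms of (\ref{eq:E}) are nonnegative. If $k\ge0.65$, then $E\ge0.072-0.048>0$. If $k\le0.65$, then $\Omega^2=h/\eps\ge11.6$, and
\[
W_*\ge1.2k-0.91+6.1(0.9-k)^2>0 .
\]

\emph{Case 2: $S>0$ and $\cos\phi\ge-1/2$.} Now $\phi>2\pi$, so $\delta\ge2.5$ by (\ref{eq:Om}). Since $A\le0.88\Omega^2$, inequalities (\ref{eq:tab}) and (\ref{eq:easy}) give
\begin{equation}\label{eq:easy3}
W_*\ge(0.432\delta^2+1.134\delta)k^2+0.346\delta^2-0.164\delta-0.88(1+\delta)^2\max(-C,0).
\end{equation}
Replace $\max(-C,0)$ by $k/2$. The resulting quadratic in $k$ is nonnegative provided that
\[
0.1936(1+s)^4\le4(0.432+1.134s)(0.346-0.164s),\qquad s=1/\delta .
\]
This holds at $s=0$ and $s=0.4$, and between them by convexity.

\emph{Case 3: $S>0$ and $\cos\phi<-1/2$.} Now $\xi\ge16/3$. If $k\le1/6$, then $\Omega^2=h/\eps\ge19.6$, so $\delta\ge3.4$. Inequality (\ref{eq:easy3}) still holds, and gives $W_*\ge0.346\delta^2-0.164\delta-0.147(1+\delta)^2>0$.

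Assume from now on that $k\ge1/6$. Taylor's formula gives $(\sin u/u)^2\ge(1+2k)/3$ on $[0,\pi/2]$, so $\Omega^2\ge9.48(1+2k)$. Since $A\ge0.871\Omega^2-0.284$,
\[
(k+C)\bigl(A-B(k-C)\bigr)\ge k(A/2-Bk)\sin^2\phi\ge0.385\,kS^2 .
\]
After minimizing (\ref{eq:E}) over $S$, it remains to prove that
\begin{equation}\label{eq:last}
E_0(k)-0.011+\frac\mu\kappa(\kappa-k)^2(1+\Omega^2)\ge\frac{(0.96-0.2k^2)^2}{1.54\,k}.
\end{equation}

For $1/6\le k\le1/2$, the left side is at least $1.2k-0.9+8.9(0.9-k)^2$. The polynomial
\[
1.54k\bigl(1.2k-0.9+8.9(0.9-k)^2\bigr)-(0.96-0.2k^2)^2
\]
is concave on this interval and positive at both ends. This proves (\ref{eq:last}) there.

For $k\ge1/2$, we use $\kappa-k=(1-k)(1-2(1+k)/\Omega^2)$. It implies
\[
(\kappa-k)^2(1+\Omega^2)\ge(1-k)^2(\Omega^2-3-4k)\ge(1-k)^2(6.48+14.96k).
\]
The left side of (\ref{eq:last}) is therefore at least
\[
1.954+2.163k-10.41k^2+6.42k^3+1.175k^4 .
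\]
This polynomial is convex on $[1/2,1]$, and its tangent at $k=0.7$ shows that it exceeds $1.8-1.37k$. The right side of (\ref{eq:last}) is also convex, and its chord over $[1/2,1]$ shows that it is below $1.78-1.4k$. This proves (\ref{eq:last}) and the lemma.
\end{proof}

\section{Global stability for all delays}\label{s:g}
We now drop assumption (\ref{eq:range}).

\begin{theorem}\label{th:main}
Let $d\ge0$ and $r>0$. The steady state $N=1$ of equation (\ref{eq:N}) is globally stable if and only if
\[
r\le2\sin\frac{\pi}{4d+2}.
\]
\end{theorem}

\begin{proof}
For $r>r_d$, the steady state is unstable by Theorem \ref{th:lm}. For $r\le r_d$, Theorem \ref{th:known} covers all parameters outside the range (\ref{eq:range}). Inside that range, Lemmas \ref{l:red}--\ref{l:three} show that the symbol of $Q$ is nonnegative on $[0,\pi]$. Propositions \ref{p:crit} and \ref{p:Q} then give global stability.
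\end{proof}

\subsection{The stability boundary}
The boundaries of local and global stability therefore coincide, and the steady state is still globally stable on the boundary. In particular, no cycle or other attractor in the positive orthant can coexist with a stable steady state. The table compares the exact threshold with the earlier sufficient condition.
\[
\begin{array}{l|ccccc}
d&2&3&4&5&10\\ \hline
\text{Theorem \ref{th:known}(iii)}&0.556&0.406&0.320&0.264&0.140\\
\text{Theorem \ref{th:main}}&0.618&0.445&0.347&0.285&0.149
\end{array}
\]

\subsection{Sampled feedback}
The theorem also applies to a population that grows in continuous time, but responds to its density only at integer times.

\begin{cor}
Let $d\ge0$ be an integer and $r>0$. The steady state $N=1$ of
\[
\dot N(t)=rN(t)\bigl(1-N(\lfloor t\rfloor-d)\bigr)
\]
is globally stable among positive solutions if and only if $r\le2\sin\frac\pi{4d+2}$.
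\end{cor}

\begin{proof}
The values $N(n)$ satisfy (\ref{eq:N}), and $N$ is monotone between consecutive integers.
\end{proof}

\end{document}
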